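# Schrödinger operators with $L^{3/2}$ potentials have the same $L^p$ multipliers as the Laplacian

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H=-\Delta+V$ on $\mathbb R^3$, with $V\in L^{3/2}$ real and zero a regular point. We prove that for every $1<p<\infty$ the $L^p$ spectral multipliers of $H$ are exactly those of $-\Delta$, with equivalent norms. We also determine, up to endpoints, the range of $p$ in which the wave operators are bounded for all such $V$: it is $6/5<p<6$. Both statements fail in the global Kato class. There, for generic small nonnegative $V$, the wave operators are bounded only on $L^2$, and the analogue of the Bochner–Riesz conjecture is false.

## 1. Introduction

Let $H=-\Delta+V$ on $\mathbb R^3$, let $P_c$ be the projection onto its continuous spectral subspace, and put $D=\sqrt{-\Delta}$. For which bounded Borel functions $m$ is $m(\sqrt H)P_c$ bounded on $L^p$?

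The natural classes of potentials are the scale-invariant ones: $L^{3/2}$, and the closure $\mathcal K_0$ of the bounded compactly supported functions in the Kato norm
$$\|V\|_{\mathcal K}=\sup_x\int\frac{|V(y)|}{|x-y|}\,dy .$$
Both contain the Lorentz space $L^{3/2,1}$, and hence all $V$ with $|V|\lesssim\langle x\rangle^{-2-\varepsilon}$.

### Previous results

All of the following assume the absence of eigenvalues and resonances in $[0,\infty)$.

*Smooth symbols.* Hong [H] proved a Hörmander theorem with $s>2$ derivatives for $V\in\mathcal K_0\cap L^{3/2,\infty}$. The classical order $s>3/2$ was reached by Mizutani [M] for $H\ge0$ and a class containing $L^{3/2}$, and by Beceanu and Goldberg [BG3, BG5] for $\mathcal K_0$.

*Bochner–Riesz means.* Under additional hypotheses, restriction estimates give sharp results in the Stein–Tomas range $p\notin(4/3,4)$; see [COSY, HYZ]. For $V\in\mathcal K_0$, the operator $(1-H)_+^\delta P_c$ is bounded on $L^p$ when $\delta>2|\frac1p-\frac12|$ [BG4].

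*Arbitrary symbols.* The wave operators $W_\pm=\operatorname{s-lim}_{t\to\pm\infty}e^{itH}e^{it\Delta}$ satisfy
$$m(\sqrt H)P_c=W_\pm\, m(D)\,W_\pm^*. \tag{1.1}$$
They are bounded on every $L^p$ if $|V|\lesssim\langle x\rangle^{-5-\varepsilon}$ (Yajima [Y]), or if $\langle x\rangle^{1+\varepsilon}V\in L^2$ (Beceanu and Schlag [BS1], correcting [Be]). The same holds under a scale-invariant smallness condition [BS2]. See [CMY] for a recent account. To my knowledge, for no $p\ne2$ was their boundedness known or disproved in the classes $L^{3/2}$ or $\mathcal K_0$.

### New results

For $V\in L^{3/2}$, we call zero *regular* if $Hu=0$ has no nonzero solution in $\dot H^1$. This is automatic if $V\geq0$ or $V$ is small. Negative eigenvalues are allowed.

**Theorem A.** *Let $V\in L^{3/2}(\mathbb R^3)$ be real, with zero regular, and let $1<p<\infty$. For every bounded Borel function $m$ on $(0,\infty)$,*
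$$\|m(D)\|_{p\to p}\le\|m(\sqrt H)P_c\|_{p\to p}\le C_{V,p}\,\|m(D)\|_{p\to p}.$$

**Theorem B.** *Under the same assumptions on $V$, the operators $W_\pm$ and $W_\pm^*$ are bounded on $L^p$*

1. *for $4/3\le p\le4$;*
2. *for $6/5<p<6$, granted the local smoothing theorem of* [O1].

**Theorem C.** *For $X=L^{3/2,1}$ or $X=\mathcal K_0$, let $\mathcal P_X=\{V\in X:V\ge0,\ \|V\|_{\mathcal K}<1\}$, with the topology of $X$. The following holds for all $V$ in a residual subset of $\mathcal P_X$.*

1. *If $X=L^{3/2,1}$, then $W_\pm$ are unbounded on $L^p$ for all $p\notin[6/5,6]$.*
2. *If $X=\mathcal K_0$, then $W_\pm$ are unbounded on $L^p$ for all $p\ne2$. Moreover, $(1-H)_+^\delta$ is unbounded on $L^p$ whenever $\delta$ is rational and $0<\delta<|\frac1p-\frac12|$.*

By C(1), Theorem A holds in a range where (1.1) cannot prove it. By C(2), Theorem A is false in $\mathcal K_0$ for every $p\in(4/3,4)\setminus\{2\}$. Indeed, for these $p$ the free means are bounded for some $\delta<|\frac1p-\frac12|$, by [L] and interpolation.

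Combining Theorems A and B(1) with the Euclidean theorems of [O1, O2] gives the Bochner–Riesz and local smoothing conjectures for $H$. For $V$ as in Theorem A, $1<p<\infty$ and $\varepsilon>0$,
$$\sup_{t>0}\|(1-H/t)_+^\delta P_c\|_{p\to p}<\infty\quad\text{if }\ \delta>\max\big(3|\tfrac1p-\tfrac12|-\tfrac12,\,0\big),$$
$$\|e^{it\sqrt H}(1+H)^{-\varepsilon}P_cf\|_{L^3(\mathbb R^3\times[1,2])}\lesssim\|f\|_3 .$$

We do not decide the endpoints $p=6/5,\,6$ of Theorem B. Nor do we decide Theorem A for potentials in Hong's class that lie outside $L^{3/2}$.

### Inputs and method

Besides classical results, we use the local smoothing estimate: if $\hat g$ is supported in $\frac12\le|\xi|\le2$ and $L\ge1$, then
$$\|e^{itD}g\|_{L^P(\mathbb R^3\times[-L,L])}\le C_\varepsilon L^{1-2/P+\varepsilon}\|g\|_P. \tag{LS$_P$}$$
For $P\ge4$ this follows from the decoupling theorem of Bourgain and Demeter [BD]. For $P=3$ it is the rescaled form of the main theorem of the preprint [O1]; see also [Wa]. **The case $P=3$ is needed only for B(2). Theorems A, B(1) and C rest on published results.**

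We work with the wave equation in norms that integrate in time first, and we sum the Born series by a Wiener-type lemma. Both ideas come from Beceanu and Goldberg [BG1, BG2]. The main new estimate is a global, lossless form of local smoothing in these norms (Proposition 4.2), proved by adapting Tao's $\varepsilon$-removal argument [T]. It controls $m(\sqrt H)P_c-m(D)P_c$ for $p<3/2$, and the wave operators for $4/3\le p\le4$. These two ranges overlap, which gives Theorem A.

## 2. Setup

In §§2–7, $V$ is as in Theorem A. We write $(f,g)=\int fg$, and take test functions in $\mathcal D=\bigcap_{1<q<\infty}L^q$. Fix $0\le\chi\in C_c^\infty((\frac12,2))$ such that the functions $\chi_k=\chi(2^{-k}\cdot)$, $k\in\mathbb Z$, sum to $1$ on $(0,\infty)$.

For $\operatorname{Im}\lambda\ge0$, let $R(\lambda)$ have kernel $e^{i\lambda|x-y|}/(4\pi|x-y|)$. For real $\lambda$ put $E(\lambda)=R(\lambda)-R(-\lambda)$. We use the following known facts; see [IJ, IS, K] and [M, §§1–3].

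- $H$ has finitely many negative eigenvalues, and its spectrum on $[0,\infty)$ is absolutely continuous. The wave operators exist and are complete.
- $I+VR(\lambda)$ is invertible on $L^{6/5}$ for all real $\lambda$.
- As $\varepsilon\downarrow0$, $(H-(\lambda+i\varepsilon)^2)^{-1}$ tends to $R_V(\lambda)=R(\lambda)(I+VR(\lambda))^{-1}$. The convergence is weak, as maps $L^{6/5}\to L^6$, and locally uniform in $\lambda\in\mathbb R$.

Put $T(\lambda)=(I+VR(\lambda))^{-1}V$. This operator is symmetric for $(\cdot,\cdot)$, and $VR_V=TR$. Stone's formula and the stationary formula for $W=W_-$ read
$$\big([(\chi_km)(\sqrt H)P_c-(\chi_km)(D)]f,g\big)=-\frac1{\pi i}\int_{\mathbb R}\lambda\,(\chi_km)(|\lambda|)\,(T(\lambda)R(\lambda)f,R(\lambda)g)\,d\lambda, \tag{2.1}$$
$$\big((W-I)\chi_k(D)f,g\big)=-\frac1{\pi i}\int_0^\infty\lambda\chi_k(\lambda)\,(T(\lambda)E(\lambda)f,R(\lambda)g)\,d\lambda. \tag{2.2}$$
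Since $W_+f=\overline{W_-\bar f}$, it suffices to treat $W$. Replacing $T(\lambda)$ by $V$ in (2.2) gives the first Born term
$$W_1=W_1[V]=-i\int_{-\infty}^0e^{-it\Delta}Ve^{it\Delta}\,dt,$$
which is bounded and skew-adjoint on $L^2$.

**Space-time notation.** For $F(z,t)$ on $\mathbb R^3\times\mathbb R$, set
$$\|F\|_{q,a}=\big\|\,\|F(z,\cdot)\|_{L^a_t}\big\|_{L^q_z},\qquad \widetilde F(\lambda)=\int e^{i\lambda t}F(t)\,dt,$$
and call the corresponding space $L^qL^a$. The symbol $*$ denotes convolution in $t$. Convolution with a Schwartz function is bounded for all the norms $\|\langle t\rangle^\beta F\|_{q,a}$. The retarded propagator
$$\mathcal Rv(x,t)=\int\frac{v(y,t-|x-y|)}{4\pi|x-y|}\,dy$$
satisfies $\widetilde{\mathcal Rv}(\lambda)=R(\lambda)\tilde v(\lambda)$.

**Reduction to unit frequency.** For a sufficiently small $\eta>0$, depending on the exponents at hand, put $1/r_\pm=\frac23\pm\eta$ and
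$$\nu(V)=\|V\|_{L^{r_+}+L^{r_-}},\qquad \|f\|_{p,*}=\sum_l2^{-\eta|l|}\|\chi_l(D)f\|_p .$$
If $\frac1s=\frac23+\frac1q$, Hölder's inequality gives
$$\|VF\|_{s,a}\le\nu(V)\max_\pm\|F\|_{q_\pm,a},\qquad \tfrac1{q_\pm}=\tfrac1q\mp\eta. \tag{2.3}$$

Let $\Lambda_k$ be one of the forms (2.1), (2.2), a Born term or remainder of (2.2), or the transpose of one of these. Dilation turns $\Lambda_k$ into $\Lambda_0$ for the potential $V_k=4^{-k}V(2^{-k}\cdot)$ and the symbol $m(2^k\cdot)$.

**Lemma 2.1.** *Let $1<p\le2$. Suppose that*
$$|\Lambda_0(f,g)|\le C\,\nu(V)\,\|f\|_{p,*}\|g\|_{p'}, \tag{2.4}$$
*with the same $C$ for all these rescalings. Then $\sum_k|\Lambda_k(f,g)|\lesssim C\|V\|_{3/2}\|f\|_p\|g\|_{p'}$.*

*Proof.* Rescaling gives $|\Lambda_k(f,g)|\le C\nu(V_k)b_k\|g\|_{p'}$, where $b_k=\sum_l2^{-\eta|l-k|}\|\chi_l(D)f\|_p$. Since $p\le2$, Littlewood–Paley theory gives $\|b\|_{\ell^2}\lesssim\|f\|_p$.

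Next, $\nu(V_k)=t^{-1/2}K(t,V;L^{r_+},L^{r_-})$ at $t=2^{-6\eta k}$, where $K$ is Peetre's functional. As $(L^{r_+},L^{r_-})_{1/2,\,3/2}=L^{3/2}$, the sequence $\nu(V_k)$ has norm $O(\|V\|_{3/2})$ in $\ell^{3/2}\subset\ell^2$. Apply Cauchy–Schwarz. ∎

In each use of (2.4), $C$ depends on $V$ only through $\|V\|_{3/2}$ and norms of the operator $\mathcal J$ constructed next. These quantities are dilation invariant.

## 3. Summing the Born series

**Lemma 3.1.** *Let $1<s<3/2$ and $1\le a<\infty$.*

1. *$I+V\mathcal R$ has a bounded inverse $\mathcal J$ on $L^sL^a$. The inverses for different exponents are consistent.*
2. *Let $\alpha>0$ and $\frac1{s_1}=\frac1s+\frac\alpha3<1$. If $v_0\in L^{s_1}L^a$ and $\langle t\rangle^\alpha v_0\in L^sL^a+L^{s_1}L^a$, then*
$$\|\langle t\rangle^\alpha\mathcal Jv_0-\mathcal J(\langle t\rangle^\alpha v_0)\|_{s,a}\lesssim\|v_0\|_{s_1,a}.$$
3. *The eigenfunctions of $H$ lie in $\mathcal D$. Hence $P_c$ is bounded on $L^p$ for $1<p<\infty$.*

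*Proof.* Say that an operator $A$ is *dominated* by a kernel $k\geq0$ if
$$\|Av(x,\cdot)\|_a\le\int k(x,y)\|v(y,\cdot)\|_a\,dy.$$
Its norm on $L^sL^a$ is then at most the norm of $k$ on $L^s$, which is at most $\|k\|_{L^s_xL^{s'}_y}$. Note that $s'>3$.

Both $V\mathcal R$ and $VR(\lambda)$ are dominated by $|V(x)|/(4\pi|x-y|)$. By the Hardy–Littlewood–Sobolev inequality, this kernel has norm $O(\|V\|_{3/2})$ on $L^s$. In the smallness claims below we may therefore assume $V\in C_c$.

*Fixed frequency.* Fix $\lambda$ with $\operatorname{Im}\lambda\ge0$ and two exponents $s,\sigma\in(1,3/2)$. Cut off the kernel of $VR(\lambda)$ near $x=y$ and near infinity, and approximate the rest uniformly by tensor products. This gives $VR(\lambda)=K_0+K_1$, where $K_1$ has kernel in $C_c\otimes C_c$, and $K_0$ is dominated by a kernel of norm less than $\frac12$ on both $L^s$ and $L^\sigma$.

If $u\in L^s$ and $(I+VR(\lambda))u=h\in L^\sigma$, then
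$$u=\sum_{n\ge0}(-K_0)^n(h-K_1u)\in L^\sigma. \tag{3.1}$$
If $He=-\mu^2e$, apply this with $u=Ve\in L^{6/5}$, $\lambda=i\mu$ and $h=0$. We find that $e=-R(i\mu)u\in W^{2,\sigma}$ for all $\sigma\in(1,3/2)$. This proves (3).

For real $\lambda$, (3.1) and the Fredholm alternative show that $I+VR(\lambda)$ is invertible on every $L^s$, consistently in $s$. The inverse differs from $(I+K_0)^{-1}$ by an operator of finite rank. Hence it is also bounded on $L^sL^a$, acting in the space variable.

*Nearby frequencies.* Let $\zeta\in C_c^\infty(\mathbb R)$ equal $1$ near $0$. We regard functions of $\lambda$ as Fourier multipliers in $t$. The operator
$$A_{\lambda_0}=\zeta\big(\tfrac{\lambda-\lambda_0}{\varepsilon}\big)\big(V\mathcal R-VR(\lambda_0)\big)$$
is dominated by $C|V(x)|\min(\varepsilon,|x-y|^{-1})$, so its norm tends to $0$ with $\varepsilon$. Thus, for small $\varepsilon$, $(I+VR(\lambda_0)+A_{\lambda_0})^{-1}$ exists and inverts $I+V\mathcal R$ at frequencies near $\lambda_0$.

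*High frequencies.* We have
$$(V\mathcal R)^2v(x,\cdot)=V(x)\int\mu_{x,y}*v(y,\cdot)\,dy,$$
where $\mu_{x,y}$ is the image of the measure $V(w)\,dw/(16\pi^2|x-w||w-y|)$ under $w\mapsto|x-w|+|w-y|$. This map has nonzero gradient almost everywhere, so $\mu_{x,y}\in L^1(\mathbb R)$. Also $\|\mu_{x,y}\|_1\lesssim\langle y\rangle^{-1}$ when $V\in C_c$.

By dominated convergence in $L^s_xL^{s'}_y$, the norm of $A_\infty=(1-\zeta(\lambda/L))(V\mathcal R)^2$ tends to $0$ as $L\to\infty$. Thus $(I-V\mathcal R)(I-A_\infty)^{-1}$ inverts $I+V\mathcal R$ at high frequencies.

All these operators commute with convolutions in $t$. A finite smooth partition of unity in $\lambda$ therefore assembles them into a two-sided inverse. The same choices can be made for any two pairs of exponents, which proves (1).

*Weights.* Let $w=\min(\langle t\rangle^\alpha,M)$. Then
$$w\mathcal Jv_0-\mathcal J(wv_0)=-\mathcal JV[w,\mathcal R]\mathcal Jv_0.$$
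Since $\alpha<1$, the commutator $[w,\mathcal R]$ is dominated by $|x-y|^{\alpha-1}$. So $V[w,\mathcal R]$ maps $L^{s_1}L^a$ to $L^sL^a$, uniformly in $M$. Letting $M\to\infty$ proves (2). ∎

Set $\mathcal T=\mathcal JV$. For $F\in L^6L^1$ we have $\widetilde{\mathcal TF}(\lambda)=T(\lambda)\widetilde F(\lambda)$.

## 4. Estimates for free waves

Fix a real even $\psi_1\in C_c^\infty((-\frac14,\frac14))$ such that $\tilde\psi_1$ vanishes to order $10$ at $0$ and has no zero in $[\frac12,2]$. The tenth derivative of a nonnegative even bump will do. Let $\psi_n$ be its $n$-fold convolution power, and let $\psi=\psi_3$. The operator $\Psi=\tilde\psi_1(D)$ is convolution with a smooth function supported in $|x|\le\frac14$. Define
$$U_nf(\cdot,t)=\frac{\sin tD}{D}\Psi^nf,\qquad U=U_3,\qquad Sf(z,t)=\int\frac{\psi(t-|z-y|)}{4\pi|z-y|}f(y)\,dy .$$
The convolution kernel of $U_n$ is $\big(\psi_n(t-|x|)-\psi_n(t+|x|)\big)/(4\pi|x|)$. Hence
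$$Uf(t)=Sf(t)-Sf(-t),\qquad\widetilde{Sf}=\tilde\psi(\lambda)R(\lambda)f,\qquad\widetilde{Uf}=\tilde\psi(\lambda)E(\lambda)f .$$
For $f\in\mathcal D$ we have $Sf\in L^qL^a$ for all $3<q<\infty$ and all $a$. This justifies the uses of Fubini's theorem below.

Split $S=S^\flat+S^\sharp$, where $S^\flat=1_{|t|\le1}S$ and $S^\sharp=1_{t>1}U$. Young's inequality gives
$$\|S^\flat f\|_{q,\infty}\lesssim\|f\|_r\qquad\text{if }\ 0\le\tfrac1r-\tfrac1q<\tfrac23. \tag{4.1}$$
The Stein–Tomas theorem gives $\|E(\lambda)f\|_4\lesssim|\lambda|^{1/4}\|\hat f(\lambda\,\cdot)\|_{L^2(S^2)}$. By Plancherel's theorem in $t$ and Minkowski's inequality,
$$\|U_n\chi_l(D)f\|_{4,2}\lesssim2^{-|l|}\|f\|_2,\qquad\|U_nf\|_{4,2}\lesssim\|f\|_2. \tag{4.2}$$
Since $U=\Psi U_2$, a bound for $U_2$ in $L^qL^a$ implies the same bound for $U$ with any larger $q$.

From now on, $P=p'$ and $\alpha=\frac2p-1=1-\frac2P$.

**Lemma 4.1.** *Let $1<p<3/2$. Each of the following norms is $O(\|f\|_{p,*})$ in the stated range.*

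- (a) $\|S^\flat f\|_{q,\infty}$, *for* $\frac13-\frac1P<\frac1q<\frac1p$.
- (b) $\|\langle t\rangle^\alpha S^\sharp f\|_{q,p}$, *for* $\frac1q\le\frac1{2P}$.
- (c) $\|S^\sharp f\|_{q,p}$, *for* $\frac1q<\frac13-\frac1{6P}$.
- (d) $\|S^\sharp f\|_{q,1}$, *for* $\frac1q<\frac13-\frac1{2P}$.

*Proof.* It suffices to gain a factor $2^{-\eta|l|}$ when $f$ has frequency $\sim2^l$.

(a) For $l\le0$, use (4.1) with $r=q$ and Bernstein's inequality. For $l>0$, the gradient of the kernel is $O(|x|^{-2}1_{|x|\le2})$, so $\|S^\flat f\|_{p,\infty}\lesssim2^{-l}\|f\|_p$. Interpolate this with (4.1).

(b)–(d) The kernel of $U_2$ is $O(\langle x\rangle^{-1})$ and is supported in $\big||t|-|x|\big|\le1$. Therefore $\|\langle t\rangle^\gamma U_2f\|_{q_0,1}\lesssim\|f\|_1$ if $\gamma<1-3/q_0$, or if $(\gamma,q_0)=(1,\infty)$. Interpolation with (4.2) gives
$$\|\langle t\rangle^{\alpha\gamma}U_2f\|_{q,p}\lesssim2^{-2|l|/P}\|f\|_p,\qquad\frac1q=\frac1{2P}+\frac\alpha{q_0}.$$
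Take $\gamma=1$ for (b) and $\gamma=0$ for (c). For (d), take $\alpha\gamma$ slightly larger than $1/P$, which is possible because $P>3$, and use Hölder's inequality in $t$. ∎

**Proposition 4.2.** *Let $3\le P<\infty$ and assume* (LS$_P$). *If $Z$ is a union of $N$ unit lattice cubes, then for every $\varepsilon>0$*
$$\int_Z\int_1^\infty|t^{-1}U_2g|^P\,t^2\,dt\,dz\lesssim_\varepsilon N^\varepsilon\|g\|_P^P. \tag{4.3}$$

*Proof.* Summing (LS$_P$) over dyadic frequencies and dyadic times gives, for $n=1,2,3$,
$$\int_{\mathbb R^3}\int_1^L|t^{-1}U_ng|^P\,t^2\,dt\,dz\lesssim_\varepsilon L^\varepsilon\|g\|_P^P. \tag{4.4}$$

*Step 1: one ball, large times.* Let $\rho\ge10$ and $L=\rho^{10}$. For $y\in\mathbb R^3$ put
$$X_y=L^P\big(B(y,\rho)\times[L,\infty),\ t^2\,dz\,dt\big).$$
With $d\omega$ the normalized measure on $S^2$, define
$$Ag(z,t)=t^{-1}U_1g(z,t)=\iint\frac{r^2\,\psi_1(t-|r\omega-z|)}{t\,|r\omega-z|}\,g(r\omega)\,dr\,d\omega,$$
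$$Bg(z,t)=\iint\psi_1(t-r+z\cdot\omega)\,g(r\omega)\,dr\,d\omega .$$
Let $\Pi g(r\omega)=\int\beta(\omega\cdot\omega')g(r\omega')\,d\omega'$, where $\beta$ is a smooth probability kernel adapted to caps of radius $1/L$.

For $|z|\le\rho$ and $t\ge L$, we have $|r\omega-z|=r-z\cdot\omega+O(\rho^2/L)$ on the supports of the integrands. So the kernels of $A-B$ and $B-B\Pi$, with respect to $dr\,d\omega$, are $O(\rho^{-8})$ and are supported in $|r-t|\le2\rho$. Both operators therefore have norm $O(\rho^{-6})$ from $L^P$ to $X_0$.

By (4.4), it follows that $B$ has norm $O(\rho^\varepsilon)$ from $L^P(dr\,d\omega)$ to $L^P(B(0,\rho)\times[L,2L],\,dz\,dt)$. But $B$ commutes with simultaneous translations of $r$ and $t$, and its kernel is supported in $|r-t|\le2\rho$. Summing over the intervals $[jL,(j+1)L]$, $j\geq1$, gives $\|Bg\|_{X_0}\lesssim\rho^\varepsilon\|g\|_P$.

Let $\Pi_y$ be $\Pi$ with centre $y$ in place of $0$. Applying the above to $\Psi g$, we get
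$$\|t^{-1}U_2g\|_{X_y}\lesssim\rho^\varepsilon\|\Pi_y\Psi g\|_P+\rho^{-6}\|g\|_P. \tag{4.5}$$

*Step 2: distant centres.* The operator $\Pi$ acts by a scalar on each space of spherical harmonics, so it commutes with the Fourier transform. Up to unimodular factors, $\Pi_y\Psi^2\Pi_{y'}$ acts on the frequency sphere $|\xi|=\lambda$ with kernel
$$\tilde\psi_1(\lambda)^2\int\beta(\omega\cdot\theta)\,e^{i\lambda(y-y')\cdot\theta}\,\beta(\theta\cdot\omega')\,d\theta .$$
By stationary phase there is an absolute constant $C_0\geq1$ such that
$$\|\Pi_y\Psi^2\Pi_{y'}\|_{2\to2}\lesssim\min\big(1,\ \rho^{C_0-1}/|y-y'|\big).$$

Let $Y$ be a set of at most $\rho$ points, each of which has at most $K$ points of $Y$ within distance $\rho^{C_0}$. Then $TT^*$ and Schur's test give $\sum_{y\in Y}\|\Pi_y\Psi g\|_2^2\lesssim K\|g\|_2^2$. Interpolating with the trivial $L^\infty$ bound,
$$\sum_{y\in Y}\|\Pi_y\Psi g\|_P^P\lesssim K\|g\|_P^P. \tag{4.6}$$

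*Step 3: covering $Z$.* Fix a large integer $M$. Set $\rho_0=N+10$ and $\rho_{j+1}=3(3\rho_j)^{C_0}$. Let $n(y,r)$ count the centres of cubes of $Z$ in $B(y,r)$. For each centre $y$ there is $0\le j<M$ with
$$n(y,\rho_{j+1})\le N^{1/M}n(y,\rho_j).$$
Fix $j$, and let $Y$ be a maximal $2\rho_j$-separated set of centres with this property. With $\rho=3\rho_j$, the balls $B(y,\rho)$, $y\in Y$, cover all cubes whose centres have the property.

Consider the points $y'\in Y$ within $\rho^{C_0}$ of a given point, and let $y^*$ minimize $n(y',\rho_j)$ among them. The balls $B(y',\rho_j)$ are disjoint and lie in $B(y^*,\rho_{j+1})$. So there are at most $N^{1/M}$ such points.

Now use (4.4) for $t\le\rho^{10}$, and (4.5)–(4.6) for $t\ge\rho^{10}$. Summing over $j$, the left side of (4.3) is at most $C_\varepsilon M\rho_M^\varepsilon N^{1/M}\|g\|_P^P$. Since $\rho_M\le(N+10)^{C(M)}$, we finish by taking $M$ large and then $\varepsilon$ small. ∎

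**Corollary 4.3.** *For $3<P<\infty$ and $\max(P,4)<q\le\infty$,*
$$\|\langle t\rangle^{-\alpha}Sg\|_{q,P}\lesssim\|g\|_P. \tag{4.7}$$
*The proof uses* (LS$_P$) *only for $P\ge4$.*

*Proof.* The part $S^\flat$ is covered by (4.1). Let $P\ge4$, and for each unit lattice cube $Q$ put
$$c_Q=\sup_{z\in Q}\|t^{-\alpha}S^\sharp g(z,\cdot)\|_P.$$
Since $U=\Psi U_2$ and $\alpha P=P-2$, (4.3) shows that the sum of $c_Q^P$ over any $N$ cubes is $O(N^\varepsilon\|g\|_P^P)$. So the $N$-th largest $c_Q$ is $O(N^{(\varepsilon-1)/P}\|g\|_P)$, and $\|c\|_{\ell^q}\lesssim\|g\|_P$ for $q>P$. For $3<P<4$, interpolate between $P=4$ and (4.2). ∎

## 5. Multipliers for $p<3/2$

Put
$$[m]_p=\sup_k\big\|\mathcal F^{-1}\big[\chi(|\xi|)\,m(2^k|\xi|)\big]\big\|_p .$$
Testing $m(D)$ on the dilates of one Schwartz function shows that $[m]_p\lesssim\|m(D)\|_{p\to p}$. The converse inequality for $1<p<3/2$ is the radial multiplier conjecture; see [GS, HNS]. We do not need it, because we can prove it for the perturbation.

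**Proposition 5.1.** *For $1<p<3/2$, we have $\|m(\sqrt H)P_c-m(D)P_c\|_{p\to p}\lesssim[m]_p$.*

*Proof.* By Lemma 3.1(3), we may take $f=P_cf\in\mathcal D$. Let $v=\mathcal TSf$, so that $\tilde v(\lambda)=\tilde\psi(\lambda)VR_V(\lambda)f$.

We first show that $v$ vanishes for $t<-1$. For $h\in L^6$ let
$$\gamma(t)=1_{t>0}\Big(\frac{\sin t\sqrt H}{\sqrt H}f,\ Vh\Big).$$
Since $f=P_cf$ and $Vh\in H^{-1}$, we have $\gamma(t)=O(\langle t\rangle)$. The Fourier transform of $e^{-\varepsilon t}\gamma$ is $((H-(\lambda+i\varepsilon)^2)^{-1}f,Vh)$. Letting $\varepsilon\to0$ gives $(v(t),h)=\psi*\gamma(t)$, which proves the claim.

The form (2.1) with $k=0$ equals
$$\Lambda_0(f,g)=-\iiint\kappa(r+t)\,v(z,r)\,Sg(z,t)\,dr\,dt\,dz,$$
where
$$\kappa(\tau)=\frac1{\pi i}\int_{\mathbb R} e^{i\lambda\tau}\,\frac{\lambda\,(\chi m)(|\lambda|)}{\tilde\psi(\lambda)^2}\,d\lambda .$$
The function $\kappa$ is odd, and $\kappa(|x|)/(4\pi|x|)$ is the convolution kernel of $(\chi m\tilde\psi^{-2})(D)$. This kernel has $L^p$ and $L^\infty$ norms $O([m]_p)$. As $\alpha p=2-p$, polar coordinates give
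$$\|\langle\tau\rangle^\alpha\kappa\|_{L^p(\mathbb R)}\lesssim[m]_p.$$

On the support of the integrand we have $r,t\ge-1$, so $\langle t\rangle\lesssim\langle r+t\rangle$. Hölder's inequality in $t$, and then in $z$, gives
$$|\Lambda_0(f,g)|\lesssim[m]_p\,\|v\|_{s,1}\,\|\langle t\rangle^{-\alpha}Sg\|_{s',P}.$$
Choose $s$ with $\max(P,4)<s'<2P$. The last factor is $O(\|g\|_P)$ by (4.7).

The exponent $\frac1q=\frac1s-\frac23=\frac13-\frac1{s'}$ lies strictly between $\frac13-\frac1P$ and $\frac13-\frac1{2P}$. So Lemma 3.1, (2.3) and Lemma 4.1(a),(d) give
$$\|v\|_{s,1}\lesssim\|VSf\|_{s,1}\lesssim\nu(V)\|f\|_{p,*}.$$
Now apply Lemma 2.1. The condition $f=P_cf$ is preserved by the rescaling. ∎

## 6. Proofs of Theorems B(1) and A

Let
$$\{F,G\}=\iint F(z,t)\,G(z,-t)\,dt\,dz=\frac1{2\pi}\int(\widetilde F,\widetilde G)\,d\lambda .$$
The form (2.2) with $k=0$ is $\{\phi*\mathcal TUf,Sg\}$, where $\phi$ is the Schwartz function with $\tilde\phi=2i\lambda\chi\tilde\psi^{-2}$.

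The expression $\{\phi*\mathcal TF,G\}$ is symmetric in $F$ and $G$, and $Uf(t)=Sf(t)-Sf(-t)$. By Lemma 2.1, $W$ is therefore bounded on both $L^p$ and $L^P$ once we show
$$|\{\phi*\mathcal TF,G\}|\lesssim\nu(V)\|f\|_{p,*}\|g\|_P\qquad\text{for }F=Sf(\pm t),\ G=Sg(\pm t). \tag{6.1}$$
The signs play no role below, since our norms are invariant under $t\mapsto-t$.

**Proof of Theorem B(1).** Take $p=4/3$, so that $P=4$ and $\alpha=\frac12$. Use (2.3) and Lemma 4.1: parts (a),(c) near $\frac1q=\frac5{18}$, and parts (a),(b) near $\frac1q=\frac19$. This gives
$$\|VF\|_{18/17,\,p}+\|\langle t\rangle^{1/2}VF\|_{9/7,\,p}\lesssim\nu(V)\|f\|_{p,*}.$$
Since $\frac{17}{18}=\frac79+\frac\alpha3$, Lemma 3.1 gives the same bound for $\|\langle t\rangle^{1/2}\mathcal TF\|_{9/7,\,p}$.

By (4.7), $\|\langle t\rangle^{-1/2}G\|_{9/2,\,4}\lesssim\|g\|_4$. This proves (6.1). Interpolation and duality finish the proof. ∎

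**Proof of Theorem A.** The upper bound follows from Proposition 5.1 for $p<3/2$, from (1.1) and Theorem B(1) for $3/2\le p\le2$, and by duality for $p>2$.

For the lower bound, let $\tau_y$ denote translation by $y$. By (4.1) and (4.2), $\|Sg\|_{6,2}\lesssim\|g\|_2$. Hence
$$\|(W-I)\chi(D)\tau_yf\|_2\lesssim\|V\,\tau_yUf\|_{6/5,\,2}.$$
The right side tends to $0$ as $|y|\to\infty$, because $V\in L^{3/2}$ and $Uf\in L^6L^2$. By scaling and density, $\|(W-I)\tau_yf\|_2\to0$ for all $f\in L^2$.

Since $m(D)=W^*m(\sqrt H)P_cW$ commutes with translations,
$$\langle m(D)f,g\rangle=\lim_{|y|\to\infty}\langle m(\sqrt H)P_c\,\tau_yf,\ \tau_yg\rangle .$$
This gives the lower bound. ∎

## 7. Proof of Theorem B(2)

In this section we use (LS$_3$). We treat $W_1$ and $W-I-W_1$ separately.

### 7.1. The first Born term

We prove that $W_1$ is bounded on $L^p$ for $6/5<p<2$. Skew-adjointness then gives the range $2<p<6$.

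Let $F=e^{itD}(\chi/\tilde\psi)(D)f$. Then
$$(W_1\chi(D)f,g)=-\iint V\,F\,Sg\,dt\,dz .$$
By Young's inequality and (4.1), $S^\flat$ contributes $O(\|V\|_r\|f\|_p\|g\|_{p'})$ for every $r\in[1,\infty]$. It remains to study
$$b(z)=\int_1^\infty|F(z,t)|\,|Ug(z,t)|\,dt.$$

Write $F=\Psi F_0$, where $F_0=e^{itD}a(D)f$ and $a\in C_c^\infty((\frac12,2))$. For any such $a$, the kernel of $e^{itD}a(D)$ obeys the standard bound
$$|K(x,t)|\lesssim\langle x\rangle^{-1}\langle|x|-|t|\rangle^{-10}\lesssim(1+|x|+|t|)^{-1}. \tag{7.1}$$

Let $Z$ be a union of $N$ unit lattice cubes. Put $\Sigma=Z\times[1,\infty)$ and $w=1_\Sigma\,|t^{-1}U_2g|^3$. We claim that
$$\int_\Sigma t|F_0|\lesssim N\|f\|_1,\qquad\int t^2w\lesssim N^\varepsilon\|g\|_3^3,\qquad\int|F_0|^2w\lesssim N^\varepsilon\|f\|_2^2\|g\|_\infty^3. \tag{7.2}$$
The first bound follows from (7.1), and the second is (4.3).

For the third, assume $\|g\|_\infty=1$, so that $w\lesssim1$. Fix $X=(z,t)\in\Sigma$ and $1\le\rho\lesssim t$. On the space-time ball of radius $\rho$ about $X$, the function $U_2g$ depends only on the values of $g$ on the shell $\big||x-z|-t\big|\le3\rho$. This shell has measure $O(t^2\rho)$. So (4.3) gives, with $X'=(z',t')$,
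$$\int_{|X'-X|\le\rho,\ t'\ge t/2}w(X')\,dX'\lesssim N^\varepsilon\rho. \tag{7.3}$$

Split $[1,\infty)$ into $O(\log2N)$ intervals $[\tau,2\tau]$ with $\tau\le8N$, and one half-line contained in $[8N,\infty)$. For each piece $I$, $TT^*$ and Schur's test give
$$\int_{Z\times I}|F_0|^2w\le\|f\|_2^2\sup_{X\in Z\times I}\int_{Z\times I}|K(X-X')|\,w(X')\,dX',$$
with $K$ as in (7.1). We bound the last integral in two cases.

- If $I=[\tau,2\tau]$, the region $|z-z'|\le4\tau$ contributes $O(N^\varepsilon\log2N)$, by (7.3) and a dyadic sum in $\rho$. The rest contributes $O(1)$, by (7.1).
- If $I$ is the half-line, the region $|z-z'|\le N$, $|t-t'|\le2N$ contributes $O(N^\varepsilon\log2N)$ in the same way. The region $|z-z'|>N$ contributes $O(|Z|/N)=O(1)$, by integrating (7.1) in time. The rest contributes $O(1)$.

This proves (7.2). On $\Sigma$ we have the identity
$$|F_0|\,|U_2g|=(t|F_0|)^{2/3}\,(t^2w)^{1/6}\,(|F_0|^2w)^{1/6}.$$
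If $|f|\le1_A$ and $|g|\le1_B$, Hölder's inequality and (7.2) therefore give
$$\int_\Sigma|F_0|\,|U_2g|\lesssim N^{2/3+\varepsilon}|A|^{5/6}|B|^{1/6}. \tag{7.4}$$

For $z,z'$ in the same unit cube,
$$|F\,Ug|(z,t)\lesssim\iint_{|h|,|h'|\le3}|F_0(z'+h,t)|\,|U_2g(z'+h',t)|\,dh\,dh' .$$
Applying (7.4) to translates of $f$ and $g$, we see that the sum of $\sup_Qb$ over any $N$ unit cubes obeys the bound in (7.4). As in Corollary 4.3, it follows that
$$\|b\|_q\lesssim|A|^{5/6}|B|^{1/6}\qquad(3<q\le\infty).$$
The proof of (4.2) also applies to $F$, so $\|b\|_q\lesssim\|f\|_2\|g\|_2$ for $2\le q\le\infty$.

Now suppose $|V|\le1_\Gamma$ for a measurable set $\Gamma$, and consider the operator with form $\iint VF\,S^\sharp g$. It is of restricted weak type $(\frac65,\frac65)$ with norm $O(|\Gamma|^{1/r})$ for every $1\le r<\frac32$. Its norm on $L^2$ is $O(|\Gamma|^{1/r})$ for every $1\le r\le2$.

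Fix $6/5<p<2$. By the Marcinkiewicz theorem, its norm on $L^p$ is $O(|\Gamma|^{1/r})$ for all $r$ in a neighbourhood of $\frac32$. Decomposing a general $V$ into level sets gives the bound $O(\|V\|_{L^{r,1}})$ for these $r$, and hence the bound $O(\nu(V))$ for small $\eta$.

Only frequencies $|\xi|\sim1$ of $f$ matter here. So (2.4) holds, and $W_1$ is bounded on $L^p$ by Lemma 2.1.

### 7.2. The remainder

We prove that $W-I-W_1$ is bounded on $L^{6/5}$ and on $L^6$. Take $p=\frac65$, $P=6$ and $\alpha=\frac23$. We need (6.1) with $\mathcal T$ replaced by the symmetric operator $\mathcal T-V=-V\mathcal R\mathcal T$.

Let $F,G$ be as in (6.1), let $v=\mathcal TF$, and write $\phi=\phi_1*\psi$ with $\phi_1$ Schwartz. We must bound
$$\{\phi_1*v,\ \psi*\mathcal RVG\}. \tag{7.5}$$

Use (2.3) and Lemma 4.1: parts (a),(c) near $\frac1q=\frac7{24}$, and part (b) near $\frac1q=\frac5{72}$. They bound $VF$ in $L^{24/23}L^p$, and $\langle t\rangle^\alpha VF$ in $L^{72/53}L^p+L^{24/23}L^p$. Since $\frac{23}{24}=\frac{53}{72}+\frac\alpha3$, Lemma 3.1 gives
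$$\|v\|_{24/23,\,p}+\|\langle t\rangle^\alpha v\|_{L^{72/53}L^p+L^{24/23}L^p}\lesssim\nu(V)\|f\|_{p,*}.$$
It therefore suffices to write $\psi*\mathcal RVG=G'+G''$ with
$$\|\langle t\rangle^{-\alpha}G'\|_{72/19,\,6}+\|\langle t\rangle^{-\alpha}G'\|_{24,\,6}+\|G''\|_{24,\,6}\lesssim\|g\|_6. \tag{7.6}$$

For $\rho=2,4,8,\dots$, let $\mathcal R_\rho$ be $\mathcal R$ with the factor $\chi(|x-y|/\rho)$ inserted. Let $\mathcal R_1$ be the remaining part, which is supported in $|x-y|\le2$. Set
$$G'=\psi*\mathcal R_1VG+\sum_{\rho\ge2}\psi*\mathcal R_\rho(1_{|t|>6\rho}VG),\qquad G''=\sum_{\rho\ge2}\psi*\mathcal R_\rho(1_{|t|\le6\rho}VG).$$

*The term $G'$.* By (4.7),
$$\|\langle t\rangle^{-\alpha}VG\|_{\sigma,6}\lesssim\|g\|_6\qquad\text{for }\ \tfrac65<\sigma\le\tfrac32 .$$
The term with $\mathcal R_1$ is handled by Young's inequality with $\sigma=\frac32$. For $\rho\ge2$, consider
$$M_\rho h=\langle t\rangle^{-\alpha}\,\psi*\mathcal R_\rho\big(1_{|t|>6\rho}\langle t\rangle^\alpha h\big).$$
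The operator $\psi*\mathcal R_\rho$ shifts time by at most $3\rho$, so the input and output times are comparable. Young's inequality gives, for $\sigma\le q$ and every $a$,
$$\|M_\rho\|_{L^\sigma L^a\to L^qL^a}\lesssim\rho^{2-3/\sigma+3/q}. \tag{7.7}$$

The space-time Fourier multiplier of $\psi*\mathcal R_\rho$ is
$$\tilde\psi(\lambda)\int\chi(r/\rho)\,e^{i\lambda r}\,\frac{\sin r|\xi|}{|\xi|}\,dr,$$
which is $O(\rho)$ by one integration by parts. Splitting time dyadically, we get $\|M_\rho\|_{L^2L^2\to L^2L^2}\lesssim\rho$. Interpolating this, with weight $\frac13$, against the case $a=\infty$ of (7.7) gives
$$\|M_\rho\|_{L^\sigma L^6\to L^qL^6}\lesssim\rho^{5/3-3/\sigma+3/q}\qquad(\tfrac65\le\sigma\le q\le6). \tag{7.8}$$

As $\sigma\downarrow\frac65$, the exponent in (7.8) with $q=\frac{72}{19}$ tends to $-\frac1{24}$, and the exponent in (7.7) with $q=24$ tends to $-\frac38$. So both sums over $\rho$ converge when $\sigma$ is close to $\frac65$.

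*The term $G''$.* Let $x$ lie in a cube $Q$ of side $\rho$, and let $Q^*$ be a large fixed dilate of $Q$. Minkowski's and Hölder's inequalities, (LS$_3$) and the support of the kernel of $S$ give
$$\|\mathcal R_\rho(1_{|t|\le6\rho}VG)(x,\cdot)\|_3\lesssim\rho^{-1}\|V\|_{3/2}\,\rho^{1/3+\varepsilon}\|g\|_{L^3(Q^*)}\lesssim\rho^{-1/6+\varepsilon}\|g\|_{L^6(Q^*)}.$$
Convolution with $\psi$ maps $L^3_t$ to $L^6_t$. Summing over a tiling by cubes $Q$, the $\rho$-th term of $G''$ has $L^{24}L^6$ norm $O(\rho^{1/8-1/6+\varepsilon}\|g\|_6)$, which is summable.

This proves (7.6), and hence the required bound for (7.5). Interpolating between $L^{6/5}$ and $L^6$ and adding §7.1 proves Theorem B(2). ∎

## 8. Proof of Theorem C

### 8.1. Reduction to the first Born term

Schur's test gives
$$\big\||V|^{1/2}R(\lambda)|V'|^{1/2}\big\|_{2\to2}\le\frac{(\|V\|_{\mathcal K}\|V'\|_{\mathcal K})^{1/2}}{4\pi}.$$
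So Kato's theory [K] applies when $\|V\|_{\mathcal K}<4\pi$. It gives the smoothing estimate
$$\int_{\mathbb R}|\lambda|\,\big\||V|^{1/2}R(\lambda)f\big\|_2^2\,d\lambda\lesssim\|V\|_{\mathcal K}\|f\|_2^2,$$
and it shows that $W=W(V)$ is unitary and equals the Born series obtained by expanding $T(\lambda)$ in (2.2). The $n$-th term is $n$-linear in the potential, with $L^2$ operator norm at most $C\prod_{i=1}^n(\|V_i\|_{\mathcal K}/4\pi)$.

Let $\Omega(V)$ denote either $W(V)$ or $(1-H)_+^\delta=W(V)(1+\Delta)_+^\delta W(V)^*$. On $\mathcal P_X$, the map $\Omega$ is continuous in the $L^2$ operator norm, and
$$\Omega(sV)=\sum_{n\ge0}s^n\Omega_n[V]\quad(0\le s\le1),\qquad\|\Omega_n[V]\|_{2\to2}\le C2^{-n}.$$

**Lemma 8.1.** *Suppose $\Omega(V)$ is bounded on $L^p$ for all $V$ in a nonmeagre subset of $\mathcal P_X$. Then*
$$|(\Omega_1[V]f,g)|\lesssim\|V\|_X\,\log^2\big(2+\|f\|_2\|g\|_2\big)$$
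*for all real $V\in X$ and all $f,g\in L^2$ with $\|f\|_p=\|g\|_{p'}=1$.*

*Proof.* The sets $\{V:\|\Omega(V)\|_{p\to p}\le M\}$ are closed, so one of them contains a neighbourhood of some $V_0\in\mathcal P_X$. By translation invariance, there is $\varepsilon>0$ such that
$$\|\Omega(V+\tau_yV_0)\|_{p\to p}\le M\qquad\text{for all }y\text{ and all }V\ge0\text{ with }\|V\|_X\le\varepsilon .$$

We claim that $W(V+\tau_yV_0)\to W(V)$ weakly as $|y|\to\infty$. It suffices to check this for each Born term, with $V,V_0$ bounded and compactly supported and $\hat f\in C_c^\infty(\mathbb R^3\setminus\{0\})$. A term containing both potentials has a resolvent between them, and is $O(1/|y|)$. The term containing only $\tau_yV_0$ tends to $0$ because $E(\lambda)f(x)=O(1/|x|)$. This proves the claim.

All these operators are unitary, so they and their adjoints converge strongly. Hence $\|\Omega(V)\|_{p\to p}\le M$ for all $V\ge0$ with $\|V\|_X\le\varepsilon$.

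For such $V$, consider the Taylor polynomial of $s\mapsto(\Omega(sV)f,g)$ of degree $d=\lceil C\log(2+\|f\|_2\|g\|_2)\rceil$. It is bounded by $M+1$ on $[0,1]$. Markov's inequality for polynomials gives
$$|(\Omega_1[V]f,g)|\le2d^2(M+1).$$
The lemma follows by linearity in $V$. ∎

### 8.2. A line of scatterers

Fix $1<p<2$ and a small constant $c>0$, and let $N$ be large. For integers $N/2\le j\le N$, let $z_j=(-j,0,0)$ and $B_j=B(z_j,c)$. For any choice of signs, $V=\sum_j\pm1_{B_j}$ satisfies
$$\|V\|_{\mathcal K}\lesssim\log N,\qquad\|V\|_{L^{3/2,1}}\lesssim N^{2/3}. \tag{8.1}$$
Given $f$, Khintchine's inequality lets us choose the signs so that
$$\|\Omega_1[V]f\|_{L^p(|x|\le3N)}\gtrsim\Big\|\Big(\sum_j|\Omega_1[1_{B_j}]f|^2\Big)^{1/2}\Big\|_{L^p(|x|\le3N)}. \tag{8.2}$$

*Wave operators.* From (2.2),
$$W_1[V]f(x)=-\int\frac{V(z)}{4\pi|x-z|}\,\big(e^{i|x-z|D}f\big)(z)\,dz .$$
Write $\xi=(\xi_1,\xi')$, and let $\hat f(\xi)=N\chi(\xi_1)\beta(N^{1/2}\xi'/c)$, where $\beta\ge0$ is a bump supported in the unit disc. Then $\|f\|_p\approx N^{1/p}$. Put
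$$\Sigma_j=\big\{x:\ \big||x-z_j|-j\big|\le c,\ \ x_1\le-N/2\big\}.$$
Each $\Sigma_j$ has measure $\approx N^2$. These sets are disjoint, since $j=|x|^2/(2|x_1|)+O(c)$ on $\Sigma_j$.

Let $x\in\Sigma_j$, $z\in B_j$ and $t=|x-z|$. On the support of $\hat f$,
$$z\cdot\xi+t|\xi|=(z_1+t)\xi_1+z'\cdot\xi'+t(|\xi|-\xi_1)=O(c).$$
So there is no cancellation, and $|W_1[1_{B_j}]f|\gtrsim1/N$ on $\Sigma_j$. By (8.2),
$$\|W_1[V]f\|_{L^p(|x|\le3N)}\gtrsim N^{3/p-1}\approx N^{2/p-1}\|f\|_p. \tag{8.3}$$

*Bochner–Riesz means.* The kernel of $(1+\Delta)_+^\delta$ is $\kappa(|x|)/(4\pi|x|)$, where
$$\kappa(r)=c_\delta\, r^{-1-\delta}\cos(r-\theta_\delta)+O(r^{-2-\delta}),\qquad c_\delta\ne0.$$
By (2.1), $\Omega_1[V]$ has kernel
$$-\int\frac{V(z)\,\kappa(|x-z|+|z-y|)}{16\pi^2|x-z|\,|z-y|}\,dz .$$
Let $f(y)=e^{-iy_1}$ on the tube $\{N\le y_1\le2N,\ |y'|\le cN^{1/2}\}$, and $f=0$ elsewhere. Then $\|f\|_p\approx N^{2/p}$.

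For $y$ in the tube and $z\in B_j$,
$$|x-z|+|z-y|=|x-z_j|+j+y_1+O(c).$$
So the product of the cosine with $f(y)$ equals
$$\tfrac12e^{i\vartheta}+\tfrac12e^{-i\vartheta-2iy_1}+O(c),$$
where $\vartheta$ depends only on $x$ and $j$. For $2N\le|x|\le3N$, this is multiplied by an amplitude of constant sign and size $\approx N^{-3-\delta}$. The second term is of lower order, by integration by parts in $y_1$. Hence $|\Omega_1[1_{B_j}]f(x)|\gtrsim N^{-1-\delta}$ for all such $x$ and all $j$. By (8.2),
$$\|\Omega_1[V]f\|_{L^p(|x|\le3N)}\gtrsim N^{3/p-1/2-\delta}\approx N^{1/p-1/2-\delta}\|f\|_p. \tag{8.4}$$

*Conclusion.* In (8.3) and (8.4), the dual function $g$ can be taken supported in $|x|\le3N$. After normalization, $\|f\|_2\|g\|_2\le N^C$. In view of (8.1), these lower bounds contradict the conclusion of Lemma 8.1 in three cases:

- $\Omega=W$, $X=L^{3/2,1}$ and $\frac2p-1>\frac23$, that is, $p<\frac65$;
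- $\Omega=W$, $X=\mathcal K_0$ and $p<2$;
- $\Omega=(1-H)_+^\delta$, $X=\mathcal K_0$ and $\delta<\frac1p-\frac12$.

Since $\Omega_1[V]$ is skew-adjoint or self-adjoint, the same contradiction arises for the exponent $p'$. So in each case the set of $V$ for which $\Omega(V)$ is bounded on $L^p$ or on $L^{p'}$ is meagre.

Take the union of these sets over rational $p$ and $\delta$. Its complement is residual, and is dense because $\mathcal P_X$ is a Baire space. Interpolation with $L^2$ extends the unboundedness to all the stated $p$. ∎
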